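\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,mdframed}
\usepackage[sc]{mathpazo}
\usepackage[colorlinks]{hyperref}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Anc}{\mathrm{Anc}}
\newcommand{\Desc}{\mathrm{Desc}}
\newcommand{\slack}{\mathrm{slack}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Life on the Boundary:\\ New Upper Bounds for Exact Preservers and Additive Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{exact distance preserver} is a subgraph that retains the distances between $p$ given pairs of vertices in an $n$-vertex graph. Weighted graphs can require $\Omega((np)^{2/3})$ edges. For unweighted graphs, the same expression is the best published upper bound when $p\geq n$, and the conjectured one when $\sqrt n\le p<n$.

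We give a trade-off that lies polynomially below $(np)^{2/3}$ for $p=n^\alpha$ and every $\alpha\in[0.77,2)$. For \textbf{undirected unweighted} graphs it yields the following.
\begin{itemize}
\item Any $n$ pairs have an exact preserver with $O(n^{1.278})$ edges. The previous bound was $O(n^{4/3})$ [Bodwin and Vassilevska Williams, SODA 2016].
\item For $p=n^{2-\eps}$, the worst-case size of an exact preserver is $p\cdot n^{\Theta(\eps^2)}$. As $\eps\to0$, the constant in our exponent is twice that in the lower bound of [Coppersmith and Elkin, SIDMA 2006]. The previous upper bound was $p\cdot n^{\eps/3}$.
\item Every graph has a $+4$ spanner with $O(n^{1.392})$ edges, improving the $\widetilde O(n^{7/5})$ bound of [Chechik, SODA 2013].
\end{itemize}
All three rest on one extremal theorem. A bridge-free path system with average degree $d$ and average length $\ell$ needs about $d\ell^2\cdot 2^{2\sqrt{\log d\log\ell}}$ points. Lattice constructions attain this form with $2\sqrt2$ in place of $2$.
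\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Exact Preservers vs. Hopsets and Additive Spanners}

This paper asks how many edges of an unweighted graph must be kept so that prescribed distances survive exactly. We first recall the structures involved.

\smallskip\noindent\textbf{Distance Preservers.}
The following notion is due to Coppersmith and Elkin \cite{CE06}.

\begin{defn}[Exact Preserver]
Let $G=(V,E)$ and $P\subseteq V\times V$. A subgraph $H\subseteq G$ is a \emph{preserver} for $P$ if $\dist_H(s,t)=\dist_G(s,t)$ for all $(s,t)\in P$. It is \emph{minimal} if no edge can be deleted from it without losing this property.
\end{defn}

Write $n=|V|$ and $p=|P|$. For undirected graphs, \cite{CE06} proved an upper bound of $O(\min\{n+\sqrt n\,p,\ n\sqrt p\})$. They also proved a lower bound of $\Omega((np)^{2/3})$ for weighted graphs. For unweighted graphs, their lower bound is
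\begin{equation}\label{eq:CE}
\Omega\big(n^{2D/(D^2+1)}\,p^{(D^2-D)/(D^2+1)}\big),
\end{equation}
where the integer $D\ge2$ is chosen to maximize the expression. Bodwin and Vassilevska Williams \cite{BVW21} improved the unweighted upper bound to $O((np)^{2/3}+np^{1/3})$ and conjectured $O((np)^{2/3}+n)$. Chen, Chen, Tan and Yang \cite{CCTY26} recently obtained $O(n^{8/9}p^{4/9})$ for $\sqrt n\le p\le n$. Bodwin \cite{Bod21} saved a subpolynomial factor when $p$ is very close to $n^2$.

\smallskip\noindent\textbf{Hopsets.}
A hopset adds weighted edges to a graph so that shortest paths use few hops. Kogan and Parter \cite{KP22} showed how to convert hopsets into preservers. For stretch $1+\eps$ in undirected graphs, their conversion gives $n^{o(1)}(n+p)$ edges, which essentially settles the approximate problem. For exact distances, applied to the sampling hopset of \cite{UY91}, it gives $\widetilde O(n\sqrt p)$ edges. That hopset is essentially optimal for weighted graphs \cite{BH23}.

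\smallskip\noindent\textbf{Additive Spanners.}
A subgraph $H\subseteq G$ is a \emph{$+k$ spanner} if $\dist_H(u,v)\le\dist_G(u,v)+k$ for all $u,v$. The optimal size exponent is $3/2$ for $k=2$ \cite{ACIM99}, and $4/3$ for constant $k\geq6$ \cite{BKMP10,AB17}. For $k=4$, the best published exponent is Chechik's $7/5$ \cite{Che13}.

\smallskip\noindent\textbf{The $(np)^{2/3}$ Barrier.}
The weighted lower bound comes from the extremal configuration of points and lines in the plane. The unweighted bound \eqref{eq:CE} is polynomially smaller, because a convex lattice polytope has few vertices relative to its volume \cite{And63}. An arbitrary graph offers no lattice and no convex body, and the published upper bounds do not capture this effect. This leads to our question.
\begin{quote}
\emph{Does the loss suffered by the lattice constructions occur in every unweighted graph?}
\end{quote}

\subsection{New Results}

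We show that a loss of the same form does occur. Graphs are undirected and unweighted throughout.

\smallskip\noindent\textbf{Exact Preservers.}
Our main result is the following trade-off.

\begin{thm}[\textbf{Unweighted Exact Preservers}]\label{thm:main}
Fix $x,y,z>0$ such that
\[
x+2\sqrt{xy}+2\sqrt{yz}>1 .
\]
Then in every $n$-vertex graph, every minimal preserver for $p\le n^{1+x-y-z}$ pairs has $O(n^{1+x})$ edges.
\end{thm}

A minimal preserver can be found in polynomial time by deleting edges one at a time.

\begin{cor}[\textbf{Below the Barrier}]\label{cor:main}
The worst-case size of a preserver for $p$ pairs satisfies the following.
\begin{enumerate}
\item For $p=n$ it is $O(n^{1.278})$.
\item For $p=n^\alpha$ with fixed $\alpha\in[0.77,2)$ it is $O((np)^{2/3}/n^{\delta})$, for some $\delta=\delta(\alpha)>0$.
\item For $p=n^{2-\eps}$ with fixed $\eps\in(0,1)$ it is $O(p\cdot n^{\eps^2/(4-4\eps)})$. It is also $\Omega(p\cdot n^{\eps^2/8-O(\eps^3)})$, by \cite{CE06}.
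\end{enumerate}
\end{cor}

Part (2) separates weighted from unweighted graphs throughout its range. Part (3) determines the order of the exponent in the dense regime. For $p=n$, our exact preservers are also sparser than the pairwise $+2$ and $+4$ spanners of \cite{CCTY26}, which have $O(n^{1.3})$ and $O(n^{1.28})$ edges. Table~\ref{tab} gives more values.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$\log_n p$ & \textbf{Previous} & \textbf{New} & \textbf{Lower bound} \eqref{eq:CE} & $(y,z)$\\ \hline
$0.8$ & $1.245$ \cite{CCTY26} & $\mathbf{1.190}$ & $1.120$ & $(0.28,\,0.11)$\\
$1.0$ & $1.334$ \cite{BVW21} & $\mathbf{1.278}$ & $1.200$ & $(0.2085,\,0.0695)$\\
$1.2$ & $1.467$ \cite{BVW21} & $\mathbf{1.383}$ & $1.320$ & $(0.145,\,0.038)$\\
$1.5$ & $1.667$ \cite{BVW21} & $\mathbf{1.573}$ & $1.540$ & $(0.061,\,0.012)$\\
$1.8$ & $1.867$ \cite{BVW21} & $\mathbf{1.812}$ & $1.805$ & $(0.011,\,0.001)$\\ \hline
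\end{tabular}
\caption{Size exponents of exact preservers. The last column lists the parameters used in Theorem~\ref{thm:main}.}\label{tab}
\end{table}

\noindent\textbf{From Preservers to Spanners.}
A standard clustering step turns Theorem~\ref{thm:main} into an all-pairs result.

\begin{thm}[\textbf{New $+4$ Spanners}]\label{thm:spanner}
Every $n$-vertex graph has a $+4$ spanner with $O(n^{1.392})$ edges, computable in polynomial time.
\end{thm}

\noindent\textbf{Bridge-Free Path Systems.}
Our tool is a theorem about the path systems of Bodwin, Hoppenworth and Trabelsi \cite{BHT23}. We need only the acyclic case, which we phrase in terms of posets.

\begin{defn}[Bridge-Free System]
A \emph{system} is a family of chains, called \emph{paths}, in a finite poset. Its \emph{points} are the elements that lie on some path. The \emph{length} of a path is its number of points, and the \emph{degree} of a point is its number of paths. A \emph{$(d,\ell)$-system} is a nonempty system with average degree at least $d$ and average length at least $\ell$.

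A system is \emph{bridge-free} if, for all points $u\preceq v$ of a path $\sigma$, no other path has two points in the interval $[u,v]=\{w: u\preceq w\preceq v\}$.
\end{defn}

With logarithms to base $2$, put
\[
\Phi(d,\ell)=d\,\ell^2\cdot 2^{2\sqrt{\log d\,\log\ell}}.
\]

\begin{thm}[\textbf{Size of Bridge-Free Systems}]\label{thm:bridge}
For every $\eps>0$, the following holds for all sufficiently large $Z$. If $d,\ell\geq Z^\eps$, then every bridge-free $(d,\ell)$-system with $N\le Z$ points has $N\geq Z^{-\eps}\,\Phi(d,\ell)$.
\end{thm}

The bound $N=\Omega(d\ell^2)$ corresponds to the reachability preservers of \cite{AB18}. It was improved in \cite{BHT23}, by a factor of at most $\min\{d,\ell^{1/5}\}$. In the other direction, the lattice constructions of \cite{CE06,AB18} have $O(d^{1+2/j}\ell^{2+j})$ points, for each integer $j\geq1$. When $j=\sqrt{2\log d/\log \ell}$, this equals $d\ell^2\cdot2^{2\sqrt{2\log d\log\ell}}$.

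\subsection{Technical Overview}

\noindent\textbf{New Notion: Thin Sets.}
In a lattice construction, each path runs along the boundary of a convex cone. Restricting to a cap of that boundary gives a smaller and denser construction. We replace cones by down-sets of the poset. A point is on the \emph{boundary} of a down-set if short routes from the point often leave the set.

Cut each path into $K$ windows. A path leaves a down-set at most once, so a boundary contains only about a $1/K$ fraction of the points. Boundaries also have a closure property: the part of a boundary that lies below one of its points $b$ is contained in the boundary of the ancestor set of $b$. We call sets with this property \emph{thin}.

\smallskip\noindent\textbf{The Key Reduction.}
Suppose that the paths can be sorted into subsystems of degree $D$, each inside a thin set. A typical point $b$ lies in about $d/D$ of these subsystems. Each of them has a dense part below $b$, and all these parts fit into a single boundary of size $N/K$. If $D$ is chosen as large as possible, the parts barely overlap. One of them then has about $(N/K)(D/d)$ points. Thus the ratio of degree to number of points grows by a factor of $K$, while the length is preserved (Lemma~\ref{lem:boundary}).

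\smallskip\noindent\textbf{Short Paths or Higher Density.}
Suppose that short routes from a typical point reach $W$ other points. If $W$ is small, the windows contain a small subsystem with short paths. If $W$ is large, we show that each path runs along about $KW$ boundaries, and so $D$ is large. The two outcomes balance at the function $\Phi$. This is a density increment argument in the tradition of Roth \cite{Roth53}.

\smallskip\noindent\textbf{From Path Systems to Preservers.}
Every edge of a minimal preserver lies on all shortest paths of some demand pair. Recording a vertex together with the time at which a path visits it turns these edges into a bridge-free system. The difficulty is that such edges may be far apart along a path, so that the graph imitates a weighted one.

We therefore apply Theorem~\ref{thm:bridge} at two scales. At the small scale, it shows that balls are large. At the large scale, we keep only a hitting set of the vertices, as in \cite{UY91,KP22}, and use slabs of distance functions as thin sets. The unknown distance between the edges cancels out.

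The use of essential edges, and of demands that pass near a common vertex, comes from \cite{BVW21}. Bounding the growth of larger balls for this purpose is an idea of \cite{CCTY26}.

\smallskip\noindent\textbf{A Concluding Remark.}
We do not determine the exact exponents. A gap to \eqref{eq:CE} remains at every density, and for small $p$ the bound $O(n+\sqrt n\,p)$ is better than ours. There are two losses. One is the constant $2$ in place of $2\sqrt2$ in Theorem~\ref{thm:bridge}. The other comes from the passage to the hitting set, and it disappears for unique edge-disjoint shortest paths (Corollary~\ref{cor:disjoint}).

\subsection{Preliminaries}

The parameter $Z$ bounds the number of points and tends to infinity. We write $A\lesssim B$ for $A\le Z^{o(1)}B$, where the $o(1)$ term depends only on constants that have been fixed. We write $A\approx B$ if $A\lesssim B\lesssim A$. A $(\gtrsim d,\gtrsim\ell)$-system is a $(d/Z^{o(1)},\ell/Z^{o(1)})$-system. Set
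\[
m=\lceil\sqrt{\log Z}\rceil,\qquad R=2\cdot4^{m+1}Z^{1/m}=2^{\Theta(\sqrt{\log Z})}.
\]

An \emph{incidence} consists of a path and one of its points. The \emph{size} $\|\cS\|$ of a system is its number of incidences. A \emph{subsystem} is a subset of the incidences, and it keeps the original order. Subsystems are \emph{disjoint} if they share no incidence. Let $\Anc(b)=\{u:u\preceq b\}$ and $\Desc(b)=\{u:u\succeq b\}$. A set $U$ is a \emph{down-set} if $\Anc(b)\subseteq U$ for all $b\in U$.

A \emph{route} from $u$ to $v$ is a sequence $u=u_0\prec\dots\prec u_j=v$, with $1\le j\le m$, in which each step $(u_{i-1},u_i)$ has both of its points on a common path.

A system stays bridge-free when we pass to a subsystem or cut paths into consecutive pieces. Two paths of a bridge-free system share at most one point. Hence a bridge-free system with $N$ points and average length at least $2$ has size at most $2N^2$.

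The next two lemmas are standard (cf.\ \cite{AB18,BHT23}) and are proved in Appendix~\ref{sec:missing}.

\begin{lem}[Cleaning]\label{lem:clean}
A system of size $I$, with at most $N$ points and at most $p$ paths, has a subsystem of size at least $I/2$ with minimum degree at least $I/(4N)$ and minimum length at least $I/(4p)$.
\end{lem}

\begin{lem}[Branching Bound]\label{lem:branch}
For $d,\ell\geq64$, every bridge-free $(d,\ell)$-system has $\Omega(d\ell^2)$ points.
\end{lem}

\section{The Key Reduction: Thin Sets $\to$ Denser Systems}

We begin with a ball-growing argument in the style of \cite{Awe85}.

\begin{lem}[Localization]\label{lem:local}
Every $(d,\ell)$-system $\cS$ with at most $Z$ points has a point $b$ and a $(d/R,\ell/R)$-subsystem in which every point other than $b$ has a route to $b$ in $\cS$.
\end{lem}

\begin{proof}
Obtain $\cS_m$ by cleaning $\cS$. Given $\cS_{j+1}$, keep the last $\lceil s/2\rceil$ points of each path of length $s$, and clean the result to obtain $\cS_j$. Each round keeps at least a quarter of the incidences. Hence all of $\cS_0\subseteq\dots\subseteq\cS_m$ have minimum degree at least $d/4^{m+1}$ and minimum length at least $\ell/4^{m+1}$.

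Let $b$ be a point of $\cS_0$ and put $B_0=\{b\}$. Given a set $B_j$ of points of $\cS_j$, define $\cT_{j+1}$ as follows. For each path that meets $B_j$ in $\cS_j$, take its prefix in $\cS_{j+1}$ up to the last such point. Let $B_{j+1}$ be the point set of $\cT_{j+1}$.

Every path of $\cT_{j+1}$ has length at least $\ell/(2\cdot4^{m+1})$, and $\|\cT_{j+1}\|\geq|B_j|\,d/4^{m+1}$. Every point of $B_{j+1}$ reaches $b$ in at most $j+1$ steps. Since $|B_m|\le Z$, some $j<m$ satisfies $|B_{j+1}|\le Z^{1/m}|B_j|$. The system $\cT_{j+1}$ is as required.
\end{proof}

\begin{defn}[Thin Sets]
Suppose that each point $b$ is assigned a set of points $T(b)$. A set $X$ is \emph{thin} if $X\cap\Anc(b)\subseteq T(b)$ for every $b\in X$. The assignment is a \emph{boundary structure of width $\nu$} if every $T(b)$ is thin and has at most $\nu$ points.
\end{defn}

Subsets of thin sets are thin. We call a subsystem thin if its point set is thin.

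\begin{lem}[From Thin Sets to Denser Systems]\label{lem:boundary}
Let $\cS$ be a bridge-free system with at most $N\le Z$ points and a boundary structure of width $\nu$. Let $X_1,\dots,X_r$ be thin sets with at most $\nu$ points each. Let $p,\mu\geq1$ and $\ell\geq2$ be integers. Suppose that there are $p$ paths such that, for each of them, at least $\mu$ of the sets $X_i$ contain at least $\ell$ of its points. Put
\[
d=\frac{p\ell}{N},\qquad d'=\frac{p\ell\mu}{r\nu},
\]
and assume $d'\geq1$. Then for some $D\gtrsim d'$, the system $\cS$ has a $(D,\gtrsim\ell)$-subsystem with $\lesssim \nu D/d$ points.
\end{lem}

\begin{proof}
Discard all other paths, so that every degree is at most $Z$, and put $I=p\ell$. For each path choose exactly $\mu$ suitable indices $i$, and for each of these choose exactly $\ell$ of its points in $X_i$. Let $\cC_i$ consist of the incidences chosen for index $i$. Summed over $i$, these systems have size $I\mu$, exactly $p\mu$ paths, and at most $r\nu$ points. Each incidence belongs to at most $\mu$ of them.

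Let $J=2^{(\log Z)^{3/4}}$, and for $j\geq0$ define
\[
d_j=J^jd'/4,\qquad \ell_j=\frac{\ell}{4(4R)^j}.
\]
Call level $j$ \emph{full} if there are disjoint thin $(d_j,\ell_j)$-subsystems of total size at least $I/4^{j+1}$.

\smallskip\noindent\textbf{Level $0$ is full.}
Take a maximal disjoint family of thin $(d_0,\ell_0)$-subsystems, and suppose that its total size is less than $I/4$. After we delete its incidences from all the $\cC_i$, their total size is still at least $3I\mu/4$. This exceeds $d_0r\nu+\ell_0p\mu=I\mu/2$. So some $\cC_i$ is still a $(d_0,\ell_0)$-system, which contradicts maximality.

\smallskip\noindent\textbf{Choosing a level.}
Degrees are at most $Z$, so for some $j=O((\log Z)^{1/4})$, level $j$ is full and level $j+1$ is not. Note that $J$, $4^j$ and $(4R)^j$ are all $Z^{o(1)}$. Delete a maximal disjoint family of thin $(d_{j+1},\ell_{j+1})$-subsystems. This removes fewer than $I/4^{j+2}$ incidences, and afterwards
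\begin{equation}\label{eq:star}
\text{no thin $(d_{j+1},\ell_{j+1})$-subsystem remains.}
\end{equation}
The family witnessing that level $j$ is full has lost less than a quarter of its total size. Keep those of its members that lost at most half of their incidences, and call what remains of them \emph{classes}. The classes are disjoint thin $(d_j/2,\ell_j/2)$-systems of total size at least $I/4^{j+2}$.

\smallskip\noindent\textbf{Many classes below one point.}
Put $D=d_j/(4R)$. A point $b$ of a class $\cC$ is \emph{good} for $\cC$ if $\cC$ has a $(D,\ell_{j+1})$-subsystem inside $\Anc(b)$. Less than half of the incidences of $\cC$ are at points that are not good. Otherwise those incidences would form a $(d_j/4,\ell_j/4)$-system, and Lemma~\ref{lem:local} would find a good point among their points.

The incidences of $\cC$ at good points therefore form a thin system of average length at least $\ell_j/4\geq\ell_{j+1}$. By \eqref{eq:star}, $\cC$ has at least $\|\cC\|/(2d_{j+1})$ good points. Summing over the classes, we find a point $b$ that is good for
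\[
s\geq \frac{I}{2\cdot4^{j+2}\,d_{j+1}N}\gtrsim \frac dD
\]
classes.

The $s$ witnessing subsystems are disjoint. They all lie in $T(b)$, since each class is thin and contains $b$. Their union is therefore thin, and its average length is at least $\ell_{j+1}$. By \eqref{eq:star}, its size is at most $d_{j+1}\nu$. Hence one of the witnesses has size at most $d_{j+1}\nu/s$. That witness has at most $d_{j+1}\nu/(sD)\lesssim\nu D/d$ points.
\end{proof}

\section{New Bounds for Bridge-Free Path Systems}

In this section we prove Theorem~\ref{thm:bridge}. The main work is the following dichotomy.

\begin{lem}[Short Paths or Higher Density]\label{lem:dichotomy}
Fix $\eps>0$. Let $\cS$ be a bridge-free $(d,\ell)$-system with $N\le Z$ points. Let $K\geq1$ be an integer and let $W>0$. Assume that $d$, $\ell/K$ and $dK^2W/N$ are all at least $Z^\eps$. Then there is a bridge-free system with at most $Z$ points of one of the following kinds:
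\begin{enumerate}
\item[(a)] a $(\gtrsim d,\gtrsim\ell/K)$-system with at most $W$ points;
\item[(b)] a $(D,\gtrsim\ell)$-system with $\lesssim ND/(dK)$ points, for some $D\gtrsim dK^2W/N$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1: Regularization.}
Points of degree below $d/2$ carry at most half of the incidences. So for some $\Delta\geq d/2$, the points with degree in $[\Delta,2\Delta)$ carry an $\Omega(1/\log Z)$ fraction of the incidences. Restrict the system to the set $V$ of these points, and let $\ell_1=\Omega(\ell/\log Z)$ be the new average length. Put $k=\lfloor\ell_1/(2K)\rfloor$. Cut the paths into consecutive pieces of exactly $Kk$ points and drop the remainders. This loses at most half of the incidences.

Replacing $d$ by $2\Delta$ and $N$ by $|V|$ only strengthens the conclusion. Replacing $\ell$ by $Kk$ costs a factor of $Z^{o(1)}$. We may thus assume that there are $p$ paths of length exactly $\ell=Kk$, that all degrees are at most $d$, and that the size $I=p\ell$ satisfies
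\[
Nd/4\le I\le Nd .
\]
Divide each path into $K$ consecutive \emph{windows} of $k$ points.

Unless (a) holds, we have the following property:
\begin{equation}\label{eq:large}
\text{every bridge-free $\big(\tfrac{d}{8R},\tfrac{k}{2R}\big)$-system on $V$ has more than $W$ points.}
\end{equation}
By Lemma~\ref{lem:branch}, such a system also has more than $\lceil d\rceil$ points. Replacing $W$ by $\max\{\lfloor W\rfloor,\lceil d\rceil\}$, we may assume that $W$ is an integer and that $W\geq d$.

\smallskip\noindent\textbf{Step 2: Short routes with low congestion.}
Put $C=\lceil mNW/(pK)\rceil$. Since $pK\le Nd\le NW$, we have $C\le2mNW/(pK)$. Choose a set $E$ of pairs $(u,c)$, each with a fixed route from $u$ to $c$ whose steps lie within windows. Take $E$ maximal subject to three conditions:
\begin{itemize}
\item the first entry of each pair has degree at least $d/32$;
\item each point is the first entry of at most $W$ pairs, and the second entry of at most $W$ pairs;
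\item each window is used by at most $C$ of the routes.
\end{itemize}

We claim that $|E|\geq NW/64$. Suppose not. Then at most $N/32$ points meet one of their two limits, and they carry at most $I/8$ incidences. Points of degree below $d/32$ carry at most $I/8$ incidences. At most $m|E|/C\le pK/64$ windows meet their limit, and they carry at most $I/64$ incidences.

After all of these are deleted, the remaining windows form a $(d/8,k/2)$-system. By Lemma~\ref{lem:local} and \eqref{eq:large}, it has a point $b$ to which at least $W$ other points have routes. Fewer than $W$ pairs of $E$ end at $b$. So we can add a pair to $E$, a contradiction.

\smallskip\noindent\textbf{Step 3: Boundaries.}
Let $\beta=2^{-13}$. A pair $(u,c)\in E$ \emph{escapes} a down-set $U$ if $u\in U$ and $c\notin U$. Let $\partial U$ be the set of points that are the first entry of at least $\beta W/16$ escaping pairs.

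The route of an escaping pair uses a window that meets both $U$ and its complement. Each path has at most one such window, because $U$ meets the path in a prefix. Hence at most $pC$ pairs escape, and
\[
|\partial U|\le\nu:=\frac{32mN}{\beta K}.
\]
Define $T(b)=\partial\Anc(b)$. If $b\in\partial U$, then $\Anc(b)\subseteq U$, and so $\partial U\cap\Anc(b)\subseteq T(b)$. Thus every set $\partial U$ is thin, and $T$ is a boundary structure of width $\nu$. We shall use the following $r=2N$ indexed thin sets:
\begin{equation}\label{eq:family}
\partial\Anc(c)\quad\text{and}\quad\partial\big(V\setminus\Desc(c)\big),\qquad c\in V.
\end{equation}

\noindent\textbf{Step 4: Many paths have many pairs.}
Consider the triples $(\sigma,u,c)$ with $(u,c)\in E$ and $u$ on the path $\sigma$. There are at least $|E|d/32\geq NWd/2^{11}$ of them. We discard two kinds of triples.

First, we discard a triple if the first step of the route of $(u,c)$ lies on $\sigma$. This removes at most $|E|\le NW$ triples.

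Second, we discard a triple if $\sigma$ has at least $k$ points $u'$ with $(u',c)\in E$. For a fixed $c$, the corresponding incidences $(\sigma,u)$ form a system with at most $W$ points and minimum length at least $k$. By \eqref{eq:large}, its size is at most $Wd/(8R)$. So this removes at most $NWd/(8R)$ triples in total.

For large $Z$, at least $NWd/2^{12}\geq2\beta p\ell W$ triples remain. Each path is in at most $\ell W$ of them. Therefore at least $\beta p$ paths are in at least $\beta\ell W$ remaining triples each. Call these paths \emph{rich}.

\smallskip\noindent\textbf{Step 5: A rich path runs along many boundaries.}
Fix a rich path $\sigma$. Let $E_\sigma$ be the set of pairs $(u,c)$ in its remaining triples, and let $M=|E_\sigma|\geq\beta\ell W$. At least $M^2/2$ ordered couples of pairs $(u,c),(u',c')\in E_\sigma$ satisfy $u\preceq u'$. Each such couple is of one of two types.
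\begin{itemize}
\item \emph{$c\not\preceq c'$.} Since $u\preceq u'\preceq c'$, the pair $(u,c)$ escapes $\Anc(c')$. We say that $(u',c')$ \emph{owns} the couple, and we associate the down-set $\Anc(c')$ with this owner.
\item \emph{$c\preceq c'$.} The first step of the route from $u$ to $c$ lies on a path other than $\sigma$. If $c\preceq u'$, that path would have two points in $[u,u']$, contradicting bridge-freeness. Hence $(u',c')$ escapes $V\setminus\Desc(c)$. We say that $(u,c)$ owns the couple, and we associate the down-set $V\setminus\Desc(c)$ with this owner.
\end{itemize}
One of the two types accounts for at least $M^2/4$ couples. Then at least $M/8$ pairs own at least $M/8$ couples of that type each.

Let $U$ be the down-set of such an owner. At least $M/8$ pairs of $E_\sigma$ escape $U$. Points outside $\partial U$ are first entries of at most $\ell\beta W/16\le M/16$ of these pairs. So $\sigma$ has at least $M/(16W)\geq\beta\ell/16$ points in $\partial U$.

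The index of $\partial U$ in \eqref{eq:family} is given by the second entry of the owner. By Step 4, fewer than $k$ pairs of $E_\sigma$ share a second entry. Hence we obtain at least $M/(8k)\geq\beta KW/8$ distinct indices.

\smallskip
Finally, apply Lemma~\ref{lem:boundary} with $\Omega(p)$ paths, length parameter $\Omega(\ell)$, $\mu=\Omega(KW)$, $r=2N$ and $\nu=\Theta(mN/K)$. Its two degree parameters are $\Omega(d)$ and $\Omega(dK^2W/(mN))$. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bridge}]
Fix $\theta\in(0,2)$ and a small $\eps>0$. Consider all choices of $x,y\geq\eps$ together with a bridge-free $(Z^x,Z^y)$-system that has $N\le Z$ points. The \emph{deficit} of such a choice is
\[
x+2y+\theta\sqrt{xy}-\log_ZN .
\]
Let $\Gamma$ be the supremum of the deficits. We show that $\Gamma\le3\sqrt\eps$ for large $Z$. The theorem then follows by taking $\theta$ close to $2$ and $\eps$ small.

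Take a choice whose deficit is at least $\Gamma-1/\log Z$. By Lemma~\ref{lem:branch}, we have $x+2y\le\log_ZN+o(1)\le1+o(1)$. If $\min\{x,y\}\le2\eps$, it follows that $\Gamma\le2\sqrt{2\eps}+o(1)$, and we are done. So assume that $x,y>2\eps$.

Let $\eta>0$ be sufficiently small in terms of $\theta$ and $\eps$. Below, the constants in $O(\cdot)$ depend only on $\eps$. Put
\[
\gamma=\theta\sqrt x\,(\sqrt y-\sqrt{y-\eta})=\frac{\theta\eta}{2}\sqrt{x/y}+O(\eta^2).
\]
Apply Lemma~\ref{lem:dichotomy} with $K=\lceil Z^\eta\rceil$ and $W=N\cdot Z^{-2\eta-\gamma-\eta^2}$. For small $\eta$, the numbers $y-\eta$ and $x-\gamma-\eta^2$ are at least $1.5\eps$. So the lemma applies, and the system it produces is an admissible choice.

In case (a), the new deficit is at least
\[
x+2(y-\eta)+\theta\sqrt{x(y-\eta)}-\log_ZW-o(1)\ \geq\ \Gamma+\eta^2-o(1).
\]
In case (b), write $D=Z^{x'}$, so that $x'\geq x-\gamma-\eta^2-o(1)$. The new deficit is at least
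\begin{align*}
x'+2y+\theta\sqrt{x'y}-(\log_ZN+x'-x-\eta)-o(1)
&\geq\Gamma+\eta-\theta\sqrt y\,\Big(\sqrt x-\sqrt{x-\gamma-\eta^2}\Big)-o(1)\\
&=\Gamma+(1-\theta^2/4)\,\eta-O(\eta^2)-o(1).
\end{align*}
Since $\theta<2$, both quantities exceed $\Gamma$ when $\eta$ is small and $Z$ is large. This is a contradiction.
\end{proof}

\section{New Distance Preservers for Unweighted Graphs}

Throughout this section, $H$ is an $n$-vertex graph, distances are measured in $H$, and $Z=2n^2$. An edge is \emph{essential} for a shortest path $\pi$ if it lies on every shortest path between the ends of $\pi$. Such an edge is also essential for every subpath of $\pi$ that contains it.

\subsection{Essential Edges $\to$ Bridge-Free Systems}

Let $\Pi$ be a family of oriented shortest paths, each with at most $\Lambda\le n$ edges. Suppose that each $\pi\in\Pi$ carries edge-disjoint subpaths of exactly $q$ edges, called \emph{marks}. Suppose also that each mark $Q$ on $\pi$ has a designated edge $e_Q\in Q$ that is essential for $\pi$. Marks on different members of $\Pi$ count as distinct.

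The \emph{time expansion} has one path for each $\pi\in\Pi$ and each $t\in\{1,\dots,\Lambda\}$. If $\pi$ starts at $s$, this path consists of the points $(v,\,t+\dist(s,v))$, where $v$ runs in order through the last vertices of the marks of $\pi$. An \emph{arc} is a pair of consecutive points of a path, labeled by that path. We order the points by reachability along arcs. This is a partial order, since time increases along every arc.

\begin{lem}\label{lem:expand}
Suppose that for any two distinct marks $Q$ and $Q'$, the edge $e_Q$ is not essential for $Q'$. Then the time expansion is bridge-free.
\end{lem}

\begin{proof}
Suppose not. Then some sequence of arcs leads from a point $(v,t)$ of a path $\sigma$ to a later point of $\sigma$, and uses an arc of another path. Truncate the sequence after the last such arc. It still ends at a later point $(v',t')$ of $\sigma$.

Let $\pi\in\Pi$ be the path underlying $\sigma$, and let $Q$ be the mark of $\pi$ that ends at $v'$. Let $Q'$ be the mark at which the last arc ends. We have $Q\neq Q'$, because a mark and the time at its last vertex determine the path of the expansion.

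The arcs describe a walk in $H$ from $v$ to $v'$ of length $t'-t=\dist(v,v')$. The last $q$ edges of this walk form $Q'$. Replace them by a shortest path that avoids $e_Q$, and substitute the resulting walk for the part of $\pi$ between $v$ and $v'$. We obtain a shortest path between the ends of $\pi$, so it contains $e_Q$. An edge occupies the same position on all shortest paths from a given source that contain it. Hence $e_Q$ is among the $q$ edges that precede $v'$, a contradiction.
\end{proof}

For $q=1$, the hypothesis only asks that the marks be distinct edges. This already handles the setting of the constructions behind \eqref{eq:CE}.

\begin{cor}\label{cor:disjoint}
Fix $\alpha\in(0,2)$. If $p\le n^\alpha$ pairs have unique and pairwise edge-disjoint shortest paths, then these paths have at most $n^{1+\alpha^2/4+o(1)}$ edges in total.
\end{cor}

\begin{proof}
Fix $x>\alpha^2/4$ and put $y=1+x-\alpha>0$. Suppose that $n$ is large and that the paths have at least $2n^{1+x}$ edges. Cut them into pieces of $\ell=\lfloor n^y\rfloor$ edges, losing at most $n^{1+x}$ edges. Make every edge a mark, and take $\Lambda=\ell$.

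The time expansion is a bridge-free $(n^x/2,\ell)$-system with at most $2n\ell$ points. By Theorem~\ref{thm:bridge}, we get $1+y\geq x+2y+2\sqrt{xy}$, that is, $\sqrt x+\sqrt y\le1$. This implies $\alpha\geq2\sqrt x$, a contradiction.
\end{proof}

\subsection{Bridge-Free Systems $\to$ Preservers}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d=n^x$, $h=\lceil n^y\rceil$ and $k=\lceil n^z\rceil$. Suppose that for arbitrarily large $n$ there is a minimal preserver $H$ with at least $5nd$ edges.

Fix an oriented shortest path in $H$ for each demand pair. By minimality, every edge is essential for one of these paths. Choose one such path as the \emph{owner} of the edge. Cut each path into \emph{pieces} containing exactly $hk$ of its owned edges. At most $phk\le4nd$ edges are left over. So we can select $P$ pieces, where $nd\le Phk\le5nd$.

Each piece contains $h$ edge-disjoint \emph{windows}. A window is the minimal subpath that contains a block of $k$ consecutive owned edges.

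\smallskip\noindent\textbf{Step 1: Marks.}
For some power of two $a\le2n$, an $\Omega(1/\log n)$ fraction of the windows have length in $(a/2,a]$. Number the windows of this length along each piece. Keep those whose number is divisible by $10$ and that are not among the last ten. Since $h$ is polynomial in $n$, the number $M$ of kept windows satisfies $M\approx Ph\approx nd/k$. On its piece, each kept window is preceded and followed by more than $4a$ edges that belong to no kept window.

For each kept window, consider the $a$ consecutive vertices of its piece that begin with its last vertex. Choose a set $S$ of $O((n\log n)/a)$ vertices that meets all these sets. The \emph{mark} of the window is a subpath of $2a$ edges that ends at such a vertex of $S$. Each mark contains its window, and marks on the same piece are at distance more than $a$ from each other.

\smallskip\noindent\textbf{Step 2: Loads.}
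The kept windows contain $Mk$ distinct owned edges. The \emph{load} of such an edge is the number of marks for which it is essential. Every load is at least $1$, and the loads sum to at most $2aM$. Hence there are an integer $f\geq1$ and a set $F$ of these edges, all with load in $[f,2f)$, such that
\begin{equation}\label{eq:load}
|F|\approx Mk\approx nd\qquad\text{and}\qquad f\lesssim a/k .
\end{equation}

\noindent\textbf{Step 3: Balls are large.}
Let $\rho=2am$. For $e\in F$, let $g(e)$ be the larger of the sizes of the radius-$\rho$ balls around the two endpoints of $e$. Let $B$ be a median of $g$ on $F$.

\begin{clm}\label{clm:balls}
$aB\gtrsim f^2\,\Phi(d,k)$.
\end{clm}

\begin{proof}
Let $F'=\{e\in F:g(e)\le B\}$, so that $|F'|\geq|F|/2$. Sample each mark independently with probability $1/f$. Call an edge of $F'$ \emph{covered} if it is essential for a sampled mark. Each edge of $F'$ is covered with probability at least $1/2$. Put $\lambda=|F'|f/(4M)\gtrsim fk$. Then
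\[
\mathbb E\big[\#\text{covered edges}-\lambda\cdot\#\text{sampled marks}\big]\geq|F'|/4 .
\]
Fix an outcome that attains this bound. Assign each covered edge to one sampled mark for which it is essential.

Now apply Lemma~\ref{lem:expand} with $q=1$ and $\Lambda=n$. The sampled marks play the role of $\Pi$, and their assigned edges play the role of marks. We obtain a bridge-free $(\gtrsim d,\gtrsim fk)$-system.

Lemma~\ref{lem:local} gives a point $b=(v,t)$ and a $(\gtrsim d,\gtrsim fk)$-subsystem whose other points have routes to $b$. By Theorem~\ref{thm:bridge}, this subsystem has $\gtrsim\Phi(d,fk)\geq f^2\Phi(d,k)$ points. Each step of a route spans time and distance at most $2a$. So all these points have their time in $[t-\rho,t]$ and their vertex within distance $\rho$ of $v$. Since $v$ is an endpoint of an edge of $F'$, there are at most $(\rho+1)B\lesssim aB$ such points.
\end{proof}

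\noindent\textbf{Step 4: The coarse system.}
Call a mark $Q$ \emph{good} if its window contains an owned edge $e_Q\in F$ with $g(e_Q)\geq B$. Fix such an edge, and let $v_Q$ be an endpoint of it whose radius-$\rho$ ball has at least $B$ vertices. The number $M'$ of good marks is at least $|F|/(2k)\gtrsim Ph$.

Sample each piece independently with probability $1/(4f)$. A good mark $Q$ \emph{survives} if its piece is sampled and $e_Q$ is essential for no other mark on a sampled piece. Fewer than $2f$ other marks have $e_Q$ as an essential edge, and none of them is on the piece of $Q$. So $Q$ survives with probability at least $1/(8f)$. Putting $\lambda'=M'/(4P)\gtrsim h$, we get
\[
\mathbb E\big[\#\text{surviving marks}-\lambda'\cdot\#\text{sampled pieces}\big]\geq\frac{M'}{16f}.
\]
A piece has at most $h$ marks. Hence in some outcome there are $P'\geq M'/(16fh)\gtrsim P/f$ pieces with at least $\lambda'$ surviving marks each.

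Let $\cS$ be the time expansion of these pieces and their surviving marks, with $q=2a$ and $\Lambda=n$. It is bridge-free by Lemma~\ref{lem:expand}. It has $nP'$ paths, each of length $\gtrsim h$. Its points lie in $S\times\{1,\dots,2n\}$, so their number $N$ satisfies $N\lesssim n^2/a$.

\smallskip\noindent\textbf{Step 5: Slabs are thin.}
For points $u=(v,t)$ and $u'=(v',t')$, define $\slack(u,u')=t'-t-\dist(v,v')$. This is nonnegative when $u\preceq u'$. For $u\preceq u'\preceq u''$, the triangle inequality gives
\[
\slack(u,u'')\geq\slack(u,u')+\slack(u',u'').
\]
It follows that the sets $T(b)=\{u\preceq b:\slack(u,b)\le4\rho\}$ are thin. Each has at most $(4\rho+1)|S|$ points. So they form a boundary structure of some width $\nu\approx n$.

For a vertex $c$ of $H$ and an integer $1\le t\le2n+\rho$, define the \emph{slab}
\[
X_{c,t}=\{(v,t')\ :\ |t'-t-\dist(c,v)|\le2\rho\},
\]
where $(v,t')$ ranges over the points of $\cS$. There are $r\approx n^2$ slabs, and each has at most $\nu$ points. Two points $u\preceq u'$ of a slab satisfy $\slack(u,u')\le4\rho$, by the triangle inequality. So slabs are thin.

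Fix a path $\sigma$ of $\cS$, and consider a surviving mark $Q$ among the first half of its marks. Let $t_Q$ be the time at which the underlying shortest path passes $v_Q$. Every point $(v,t')$ in the second half of $\sigma$ satisfies $t'-t_Q=\dist(v_Q,v)$. Therefore the second half of $\sigma$ lies in $X_{c,t}$ whenever $\dist(c,v_Q)\le\rho$ and $t_Q\le t\le t_Q+\rho$.

The vertices $v_Q$ lie more than $a$ apart on a shortest path. So each vertex $c$ is within distance $\rho$ of only $O(m)$ of them. Hence the second half of $\sigma$ lies in at least $\mu$ slabs, where by Claim~\ref{clm:balls}
\[
\mu\gtrsim hB\rho\gtrsim hf^2\,\Phi(d,k).
\]

\noindent\textbf{Step 6: Conclusion.}
Apply Lemma~\ref{lem:boundary} to the slabs, with $nP'$ paths and a length parameter $\ell\approx h$. We have $nP'\ell\gtrsim n^2d/(kf)$. Using \eqref{eq:load}, the two degree parameters of the lemma satisfy
\[
\frac{nP'\ell}{N}\gtrsim\frac{da}{kf}\gtrsim d
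\qquad\text{and}\qquad
\frac{nP'\ell\,\mu}{r\nu}\gtrsim\frac{dh\,\Phi(d,k)}{kn}\approx n^{x'},
\]
where $x'=2x+y+z+2\sqrt{xz}-1$. The hypothesis of the theorem says that $1<x+2\sqrt y\,(\sqrt x+\sqrt z)$. Therefore
\begin{equation}\label{eq:xprime}
x'>(\sqrt x+\sqrt z-\sqrt y)^2\geq0 .
\end{equation}
So the lemma applies. It gives a bridge-free $(D,\gtrsim h)$-system with $\lesssim nD/d$ points, where $D\gtrsim n^{x'}$. By Theorem~\ref{thm:bridge},
\[
n\gtrsim d\,h^2\cdot2^{2\sqrt{\log D\,\log h}}.
\]
Letting $n\to\infty$ and using \eqref{eq:xprime}, we obtain
\[
1\ \geq\ x+2y+2\sqrt{x'y}\ \geq\ x+2y+2\sqrt y\,(\sqrt x+\sqrt z-\sqrt y)\ =\ x+2\sqrt{xy}+2\sqrt{yz}\ >\ 1 .
\]
This contradiction proves the theorem.
\end{proof}

The parameter choices for Corollary~\ref{cor:main} appear in Appendix~\ref{sec:missing}.

\section{New Additive Spanners}

We combine Theorem~\ref{thm:main} with the standard clustering of high-degree vertices \cite{ACIM99,Che13}.

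\begin{mdframed}
\textbf{Algorithm $\mathsf{PreserverToSpanner}$}

\noindent\textbf{Input:} An $n$-vertex graph $G$.\qquad \textbf{Output:} A $+4$ spanner of $G$.
\begin{enumerate}
\item Call a vertex \emph{heavy} if its degree is at least $n^{0.392}$. Add all edges that have an endpoint which is not heavy.
\item Greedily choose a set $S$ of $O(n^{0.608}\log n)$ vertices that contains a neighbor of every heavy vertex. Add one edge from each heavy vertex to $S$.
\item Add a minimal preserver for $S\times S$.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
The first two steps add $O(n^{1.392})$ edges. For large $n$ we have $|S|^2\le n^{1.217}$. Apply Theorem~\ref{thm:main} with $x=0.392$, $y=0.14$ and $z=0.035$. Here $1+x-y-z=1.217$, and
\[
x+2\sqrt{xy}+2\sqrt{yz}>0.392+0.4685+0.14>1 .
\]
So the third step also adds $O(n^{1.392})$ edges.

For the stretch, consider a shortest path in $G$. If it has no heavy vertex, it is contained in the spanner. Otherwise, let $u$ and $v$ be its first and last heavy vertices. The parts of the path before $u$ and after $v$ are in the spanner. Let $s,t\in S$ be the neighbors of $u$ and $v$ chosen in Step 2. The spanner joins $u$ to $v$ by a walk of length $2+\dist_G(s,t)\le\dist_G(u,v)+4$.
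\end{proof}

\appendix
\section{Missing Proofs}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
Repeatedly delete a point of degree less than $I/(4N)$, or a path of length less than $I/(4p)$. Each of the two kinds of deletion removes at most $I/4$ incidences in total.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:branch}]
Clean the system, keep the first $\lceil s/2\rceil$ points of each path of length $s$, and clean again. The result $\cS'$ has minimum degree at least $d/16$ and minimum length at least $\ell/16$. Each of its incidences is followed by at least $\ell/16$ points on the original path.

Fix a path $\sigma$ of $\cS'$. Consider the triples $(v,\tau,w)$ in which $v$ is a common point of $\sigma$ and a path $\tau\ne\sigma$ in $\cS'$, and $w$ follows $v$ on the original path $\tau$. There are $\Omega(d\ell^2)$ such triples.

Suppose that $(v,\tau,w)$ and $(v',\tau',w)$ are two of them, with $v\preceq v'$. If $\tau\neq\tau'$, then $\tau'$ has two points in the interval $[v,w]$ of $\tau$, which is impossible. So $\tau=\tau'$, and then $v=v'$ because $\tau$ meets $\sigma$ only once. Thus distinct triples have distinct last entries.
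\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Take $x=0.278$, $y=3x/4$ and $z=x/4$. Then $x+2\sqrt{xy}+2\sqrt{yz}=(1+3\sqrt3/2)\,x>1$.

(2) Put $x=(2\alpha-1)/3$ and $w=(2-\alpha)/3$. Then $n^{1+x}=(np)^{2/3}$, $1+x-w=\alpha$ and $x+2w=1$. With $y=3w/4$ and $z=w/4$, the hypothesis of Theorem~\ref{thm:main} becomes $\sqrt{3xw}+\sqrt3\,w/2>2w$. This holds whenever $x/w\geq0.43$, and hence for all $\alpha\geq0.77$. The inequality is strict, so it still holds after $x$ and $w$ are both decreased by a small $\delta>0$.

(3) Put $w=\eps^2/(4-4\eps)$ and $x=1-\eps+w$. Then $x+2\sqrt{xw}>1-\eps+2\sqrt{(1-\eps)w}=1$. Apply Theorem~\ref{thm:main} with a sufficiently small $z>0$ and $y=w-z$. It gives $O(n^{1+x})=O(p\cdot n^w)$ edges.

For the lower bound, the expression in \eqref{eq:CE} equals $p\cdot n^{(\eps(D+1)-2)/(D^2+1)}$. The best $D$ does at least as well as $D=\lceil4/\eps\rceil$, for which the exponent of $n$ is at least $\eps^2/8-O(\eps^3)$.
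\end{proof}

\end{document}
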